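\documentclass{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pro}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\title{Sharp bounds for the divisors of random polynomials of $\Z[X]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a random monic polynomial of degree $n$ whose other coefficients are independent and uniform on a segment of $N$ integers. Bazin proved that $A$ is reducible with probability at most $\Pro(A(0)=0)+O(1/\sqrt n)$ when $N\ge10^8$ and $n$ is large compared to the coefficients. We show that for every segment with $N\ge2$ and all $1\le k<n/2$,
$$\Pro\big(A(0)\ne0\text{ and $A$ has a divisor of degree in }[k,n/2]\big)=O\Big(\Big(\frac{3k}{N^2n}\Big)^{k/2}\Big),$$
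with an absolute implied constant. Up to the value of the constant $3$, this is optimal simultaneously in $N$, $n$ and $k$. For centred segments we find the exact rate at both ends of the range of $k$. We also show that, as $N$ grows subexponentially with $n$, the probability of two non-cyclotomic factors decays at a rate given exactly by Lehmer's constant.
\end{abstract}

\section{Introduction}
\subsection{Main results}

Throughout, $A=X^n+\sum_{j<n}a_jX^j$ has independent integer coefficients $a_j$ with laws $\mu_j$, and divisors are monic elements of $\Z[X]$. We speak of the \emph{uniform case} when every $\mu_j$ is uniform on the same segment $\{a,\dots,a+N-1\}$, with $N\ge2$. The segment is \emph{centred} if it equals $\{-H,\dots,H\}$. For an integer $k\ge1$, let $U_k$ consist of $0$ and the roots of unity of degree less than $k$. Building on work of Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK}, Bazin proved the following.

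\begin{theorem}[Bazin \cite{Ba}]\label{bazin}
In the uniform case, suppose that $n\ge(\log(|a|+N))^3$. If $N\ge10^8$, then $\Pro(A\text{ reducible})\le\Pro(a_0=0)+O(1/\sqrt n)$. If $N\ge N_0(k)$, then
$$\Pro(A\text{ reducible})=\Pro\big(\exists\omega\in U_k:A(\omega)=0\big)+O_k(n^{-k/2}).$$
\end{theorem}

The quantity behind these error terms is
$$P_k:=\Pro\big(a_0\ne0\text{ and $A$ has a divisor of degree in }[k,n/2]\big).$$
It has been studied in two separate regimes. For fixed $n$ and centred segments, van der Waerden \cite{vdW} showed that $P_k\asymp_nN^{-k}$ when $k<n/2$, with an extra factor $\log N$ when $k=n/2$.

For a fixed law and $n\to\infty$, Breuillard and Varj\'u \cite{BV} obtained the expansion of Theorem \ref{bazin} from the Riemann hypothesis for Dedekind zeta functions. A proof of that hypothesis has been announced \cite{ERH}; we do not use it. Kogler \cite{Kog} recently treated $0,1$ polynomials unconditionally. He showed that their non-cyclotomic part is irreducible outside an event of probability $O(\exp(-cn/(\log n)^4))$, and his estimates give $P_k\ll(3/4)^{n/4}+2^{-k/2}$ in that model. The error terms in \cite{Ba,BKK,BV} do not decay with $N$.

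Our main result covers both regimes and everything between them.

\begin{theorem}\label{main}
There is an absolute constant $K$ such that, in the uniform case, for all $a\in\Z$, $N\ge2$ and $1\le k<n/2$,
\begin{equation}\label{upper}
P_k\le K\Big(\frac{3k}{N^2n}\Big)^{k/2}.
\end{equation}
In particular, $\Pro(A\text{ reducible})\le\Pro(a_0=0)+O\big(1/(N\sqrt n)\big)$ for all $n\ge3$.

If the segment is centred, then also $P_k\ge\frac19\big(\frac{3k}{4N^2n}\big)^{k/2}$, and as $k\to\infty$ we have, uniformly in $N$,
$$P_k^{1/k}\sim\sqrt{\frac{6k}{\pi(N^2-1)n}}\quad\text{if }k/n\to0,\qquad\qquad P_k^{1/k}\sim\frac1N\quad\text{if }k/n\to\frac12.$$
\end{theorem}

By van der Waerden's result, the range $k<n/2$ cannot be enlarged. We deduce a form of Theorem \ref{bazin} with no condition on the segment. Let $\theta_d$ be the least Mahler measure of a monic irreducible non-cyclotomic polynomial of degree $d$ other than $X$.

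\begin{theorem}\label{expansion}
In the uniform case, for all $a\in\Z$, $N\ge2$ and $n>2k$,
$$\Pro(A\text{ reducible})=\Pro\big(\exists\omega\in U_k:A(\omega)=0\big)+O_k\Big((N\sqrt n)^{-k}+\sum_{1\le d<k}N^{-d}\theta_d^{-n}\Big).$$
\end{theorem}

For $k=2$ the error is $O(1/(N^2n)+2^{-n}/N)$. The second term is needed: for fixed $n$ and large centred segments, the integer roots other than $0,\pm1$ contribute $(2\zeta(n-1)-2+o(1))/N$, by work of Chela \cite{Ch}.

One may finally ask what remains when all roots of unity are set aside. Put $\Lambda:=\inf_d\theta_d$, so that Lehmer's conjecture reads $\Lambda>1$. It is observed in \cite{BV} that an exponentially small error would imply this conjecture. For growing segments we determine the rate unconditionally.

\begin{theorem}\label{lehmer}
In the uniform case with a centred segment, let $N\to\infty$ with $\log N=o(n)$. Then, counting factors with multiplicity,
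$$\Pro\big(a_0\ne0\text{ and $A$ has at least two non-cyclotomic irreducible factors}\big)=\Lambda^{-n}e^{o(n)}.$$
\end{theorem}

\subsection{A master theorem}

Theorem \ref{main} follows from a result about general laws. Let $\widehat\mu(\theta):=\sum_x\mu(x)e^{2\pi ix\theta}$. Writing $n=\ell k+s$ with $0\le s<k$, we set
$$I_\lambda:=\max_j\int_0^1|\widehat{\mu_j}(\theta)|^\lambda\,d\theta,\qquad J_k:=I_\ell^{\,k-s}I_{\ell+1}^{\,s}.$$

\begin{theorem}\label{master}
Let $L\ge2$. Suppose that all the $\mu_j$ are supported on one segment of $N\ge2$ integers, and that their atoms are at most $\rho:=\min(1-1/L,\,L/N)$. Then for $1\le k<n/2$,
$$P_k\le\exp\big(O_L(k/\log 2k)\big)\,J_k.$$
\end{theorem}

The uniform case satisfies the hypothesis with $L=2$. Every fixed finitely supported law other than a point mass satisfies it for some $L$.

\begin{remark}
If all the $\mu_j$ equal a law $\mu$ with $\widehat\mu\ge0$, then $P_k\ge\mu(1)^3J_k$ (see Section \ref{segment}). When $\mu(1)>0$, Theorem \ref{master} therefore gives the exact exponential rate for every ratio $k/n$. We do not know whether the factor $\exp(O_L(k/\log2k))$ can be replaced by a constant.
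\end{remark}

\subsection{Definitions and notations}

From now on the hypothesis of Theorem \ref{master} is in force. Unless indicated otherwise, the positive constants $C,c$ and all implied constants depend only on $L$, and they may change from line to line. The \emph{box} is the set of monic polynomials of degree $n$ whose other coefficients lie in the segment. Each of its elements has probability at most $\rho^n$.

We write $\|\cdot\|$ for the Euclidean norm of the coefficients, which is also the $L^2$ norm on the unit circle. The Mahler measure of a monic polynomial $D$ is $M(D):=\prod_{D(\alpha)=0}\max(1,|\alpha|)$. It is multiplicative, and $M(D)\le\|D\|$ by Landau's inequality. If $D$ has degree $k$, reflecting roots in the unit circle gives a polynomial
\begin{equation}\label{reflect}
Q(z)=\prod_{i=1}^k(1-\beta_iz)\quad\text{with }|\beta_i|\le1\text{ and }|D(z)|=M(D)|Q(z)|\text{ for }|z|=1.
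\end{equation}
Let $\nu_k(T)$ be the number of monic $D\in\Z[X]$ of degree $k$ with $M(D)\le T$. Let $p_k$ be the probability that $a_0\ne0$ and $A$ has a divisor of degree exactly $k$.

\subsection{Outline of the proof of Theorem \ref{master}}

Like Konyagin \cite{Kon}, we take a union bound over the possible divisors, sorted by Mahler measure. With the estimate $\nu_k(T)\le T^{(1+o(1))k}$ of Dubickas and Konyagin \cite{DK} (for $T\ge2$), this method reaches degrees of order $n/\log n$. To reach $n/2$ we use the following count.

\begin{prop}\label{count}
For all $k\ge1$ and $T\ge1$ we have $\nu_k(T)\le C^k(1+T/\sqrt k)^k$. If $T\le bk^{2/5}$, then $\nu_k(T)\le\exp(O_b(k/\log2k))$.
\end{prop}

The idea is that a rough majorant of $|D|$ on the unit circle lets us predict each coefficient of $D$ from the previous ones, and that few majorants are needed. Such linear prediction is familiar from Szeg\H o's theory and from Pisot's work on integer sequences.

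Suppose that $A=DE$ and that the coefficients of $A$ are bounded. One of the two factors then has Mahler measure $O(n^{1/4})$, so it belongs to a list of subexponential size. For each member of the list we use a sharp Littlewood--Offord bound.

\begin{prop}\label{fixed}
Let $1\le k\le n/2$. If $B\in\Z[X]$ is monic, $\deg B\ge k$ and $B(0)\ne0$, then $\Pro(B\mid A)\le J_k$.
\end{prop}

This refines the H\"older argument for Hal\'asz-type inequalities given by Ferber, Jain and Zhao \cite{FJZ}. When $N$ is large, both factors may have large Mahler measure. Such factors are numerous, but each has few multiples in the box. Balancing these two effects, we prove in Section \ref{degree-k} the following bound.

\begin{prop}\label{exact}
For $1\le k<n/2$ we have $p_k\le\exp(O(k/\log2k))J_k$. For $k=n/2$ the same bound holds with an extra factor $\log2N$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{master}]
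Lemma \ref{J} below gives $J_{k+i}\le N^{-ci}J_k$ for $k+i\le n/2$. The function $k/\log2k$ is subadditive, so summing Proposition \ref{exact} over the degrees $k+i$ gives
$$P_k\le e^{Ck/\log2k}J_k\Big(1+\log(2N)\sum_{i\ge1}e^{Ci/\log2i}N^{-ci}\Big).$$
The bracket is bounded uniformly in $N\ge2$.
\end{proof}

\section{Ruling out divisors of degree $k$}\label{degree-k}
\subsection{Preliminary results}

By H\"older's inequality, $\log I_\lambda$ is convex in $\lambda$. It is also nonincreasing.

\begin{lemma}\label{J}
If $\mu_0$ has variance at most $\sigma^2$, where $\sigma\ge1/2$, then for all integers $m\ge1$,
\begin{equation}\label{Ilow}
I_m\ge\big(2\pi\sigma^2(m+2)\big)^{-1/2}.
\end{equation}
Moreover, $J_k\ge(k/(\pi N^2n))^{k/2}$ for $k\le n/2$, and $J_{k+1}\le N^{-c}J_k$ for $k+1\le n/2$.
\end{lemma}
\begin{proof}
We have $|\widehat{\mu_0}(\theta)|^2\ge1-4\pi^2\sigma^2\theta^2$, so $I_m\ge\frac1{2\pi\sigma}\int_{-1}^1(1-x^2)^{m/2}dx$. This Wallis integral is at least $\sqrt{2\pi/(m+2)}$, which proves \eqref{Ilow}. Taking $\sigma=N/2$ and using the inequality of the means, we get $J_k\ge(\frac\pi2N^2(n/k+2))^{-k/2}$. This gives the second claim, since $n/k\ge2$.

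Let $\psi$ interpolate $\log I_m$ linearly between the integers, so that $\log J_k=k\psi(n/k)$. The slope of $x\mapsto x\psi(n/x)$ is $\psi(\lambda)-\lambda\psi'(\lambda)$, where $\lambda=n/x$. Since $\psi$ is convex, this is nonincreasing in $\lambda$. For $\lambda>2$ it is therefore at most $3\psi(2)-2\psi(3)$. Hence $J_{k+1}\le\gamma J_k$ with $\gamma:=I_2^3/I_3^2$.

Parseval's identity gives $I_2\le\rho$, so $\gamma\le C/N$ by \eqref{Ilow}. Also, $(\int|\widehat\mu|^2)^3<(\int|\widehat\mu|^3)^2$ for every law $\mu$ other than a point mass. For bounded $N$, the laws we allow form a compact set up to translation, so $\gamma\le1-c$. Together these bounds give $\gamma\le N^{-c}$.
\end{proof}

\begin{lemma}\label{triangular}
Let $R>0$, and for $1\le j\le m$ let $\lambda_j$ be a complex-valued function of $x_1,\dots,x_{j-1}$. The number of $x\in\Z^m$ with $\sum_j|x_j+\lambda_j|^2\le R^2$ is at most $(1+26R/\sqrt m)^m$.
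\end{lemma}
\begin{proof}
Let $y_j$ be the sum of $x_j$ and an integer nearest to $\operatorname{Re}\lambda_j$. The map $x\mapsto y$ is injective, and $|y_j|\le2|x_j+\lambda_j|$. Put $u=R/\sqrt m$. For every $t>0$, the number of $y\in\Z^m$ with $\|y\|\le2R$ is at most
$$\Big(e^{4tu^2}\sum_{v\in\Z}e^{-tv^2}\Big)^m.$$
The sum is at most $1+\min(\sqrt{\pi/t},2/t)$. If $u\ge1$, take $t=1/(4u^2)$; the bracket is then at most $e(1+2\sqrt\pi u)\le13u$. If $u<1$, take $t=1/(4u)$; it is then at most $(1+2u)(1+8u)\le1+26u$.
\end{proof}

The next lemma is a one-sided form of a classical entropy bound of Birman and Solomyak \cite{BS}.

\begin{lemma}\label{majorant}
Let $m\ge1$ be an integer and $\Gamma>0$. There is a set $\mathcal W$ of at most $2^{14m}$ continuous real functions of mean zero on $\R/\Z$ with the following property. Every real $C^2$ function $\phi$ of mean zero with $\int|\phi''|\le\Gamma$ satisfies $\phi\le w+4\Gamma/m^2$ for some $w\in\mathcal W$.
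\end{lemma}
\begin{proof}
Put $\eps=\Gamma/m^2$. For $i\in\Z/m\Z$ let $b_i=\frac1m\int_{i/m}^{(i+1)/m}|\phi''|$, so that $\sum b_i\le m\eps$. On the $i$-th interval, $\phi$ differs from its linear interpolant by at most $b_i$. Define
$$y_i=\big\lceil(\phi(i/m)+b_{i-1}+b_i)/\eps\big\rceil,$$
and let $u$ be the piecewise linear function with $u(i/m)=\eps y_i$. Then $u\ge\phi$ and $\int u\le\eps+\frac3m\sum b_i\le4\eps$.

The second difference of the sequence $\phi(i/m)$ at $i$ is at most $b_{i-1}+b_i$ in absolute value. Adding the contributions of $\phi$, of the $b_i$ and of the rounding, we obtain
$$\sum_i|y_{i+1}-2y_i+y_{i-1}|\le2m+8m+2m.$$
These integer second differences thus have at most $2^m\binom{13m}m\le2^{14m}$ possible values. They determine $w:=u-\int u$, and $\phi\le w+4\eps$.
\end{proof}

\subsection{Proof of Proposition \ref{count}}

We show that for every integer $m\ge1$,
\begin{equation}\label{count-m}
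\nu_k(T)\le2^{14m}\big(1+26e^{321k/m}\,T/\sqrt k\big)^k.
\end{equation}
The first claim follows with $m=k$. For the second, take $m=\lceil6420k/\log2k\rceil$, which makes the bracket $1+O_b(k^{-1/20})$.

Let $D$ be counted by $\nu_k(T)$, let $Q$ be given by \eqref{reflect}, and put $r=\sqrt{m/(m+1)}$. For $|\zeta|\le1$ we have
$$|1-r\zeta|^2-r|1-\zeta|^2=(1-r)(1-r|\zeta|^2)\ge0.$$
Hence $|Q(z)|\le r^{-k/2}|Q(rz)|\le e^{k/m}|Q(rz)|$ for $|z|=1$. The function $\phi(t):=\log|Q(re^{2\pi it})|$ has mean zero, and
$$\int_0^1|\phi''|\le4\pi^2\sum_{j=1}^k\int_0^1\frac{dt}{|1-r\beta_je^{2\pi it}|^2}\le\frac{4\pi^2k}{1-r^2}\le80km.$$
Write $D^*(z):=z^kD(1/z)=1+d_1z+\dots+d_kz^k$. Since $D$ is real, $|D^*|=|D|$ on the unit circle. Lemma \ref{majorant} with $\Gamma=80km$ therefore gives $w\in\mathcal W$ such that
\begin{equation}\label{major}
|D^*(e^{2\pi it})|\le Re^{w(t)}\quad\text{for all }t,\qquad R:=Te^{321k/m}.
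\end{equation}

Now fix $w\in\mathcal W$. As $w$ has mean zero, there is a holomorphic function $G$ on the unit disc with $G(0)=1$ such that $-\log|G|$ is the Poisson integral of $w$. If $D$ satisfies \eqref{major}, then $|D^*G|\le R$ on the disc by the maximum principle. By Parseval's identity, the Taylor coefficients of $D^*G$ have $\ell^2$ norm at most $R$. For $1\le j\le k$, the $j$-th of them is $d_j$ plus a function of $d_1,\dots,d_{j-1}$. By Lemma \ref{triangular}, at most $(1+26R/\sqrt k)^k$ polynomials $D$ satisfy \eqref{major}. Summing over $w$ proves \eqref{count-m}. \qed

\subsection{Proof of Proposition \ref{fixed}}

Let $d=\deg B$, and let $v_j$ be the class of $X^j$ in $\Z[X]/(B)\cong\Z^d$. By Fourier inversion,
$$\Pro(B\mid A)\le\int_{(\R/\Z)^d}\prod_{j<n}f_j(\theta)\,d\theta,\qquad f_j(\theta):=|\widehat{\mu_j}(v_j\cdot\theta)|.$$
Call $S\subset\{0,\dots,n-1\}$ \emph{free} if $|S|\le k$ and the vectors $(v_j)_{j\in S}$ are linearly independent. The free sets form a matroid. Since $B(0)\ne0$ and $d\ge k$, any $k$ consecutive indices form a free set.

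Let $\Pi$ be the convex hull of the indicator vectors of the free sets. Cut $\{0,\dots,n-1\}$ into $\ell$ blocks of length $k$ and one block of length $s$. Averaging all the blocks shows that $\Pi$ contains the constant vector $1/(\ell+1)$. Averaging the full blocks shows that it contains a vector with coordinates at most $1/\ell$ and with sum $k$, which is the largest sum possible in $\Pi$.

By a theorem of Edmonds \cite{Ed}, for any $y\ge0$ all the maximal elements of $\{x\in\Pi:x\le y\}$ have the same coordinate sum. We apply this with $y$ the constant vector $1/\ell$, and pick a maximal element above the constant vector $1/(\ell+1)$. This gives $x\in\Pi$ with
$$\frac1{\ell+1}\le x_j\le\frac1\ell\quad\text{for all }j,\qquad\sum_jx_j=k.$$

Write $x=\sum_Sw_S\mathbf 1_S$ as a convex combination over free sets. For free $S$, the variables $(v_j\cdot\theta)_{j\in S}$ are independent and uniform on $\R/\Z$. H\"older's inequality then gives
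$$\int\prod_jf_j=\int\prod_S\Big(\prod_{j\in S}f_j^{1/x_j}\Big)^{w_S}\le\prod_S\prod_{j\in S}I_{1/x_j}^{\,w_S}=\prod_jI_{1/x_j}^{\,x_j}.$$
Finally, $I_\lambda\le I_\ell^{\ell+1-\lambda}I_{\ell+1}^{\lambda-\ell}$ for $\ell\le\lambda\le\ell+1$. So the product is at most $I_\ell^{(\ell+1)k-n}I_{\ell+1}^{n-\ell k}=J_k$. \qed

\subsection{Ruling out large Mahler measure}

In the rest of this section, $1\le k\le n/2$ and $h:=n-k$. The first lemma makes the position of the segment irrelevant.

\begin{lemma}\label{shift}
If $DE$ lies in the box, then $M(D)M(E)\le15N\sqrt n$ or $\min(M(D),M(E))\le5$.
\end{lemma}
\begin{proof}
Write $A=DE$ and $b=|a_{n-1}-1|$, so that $|a_0|\le b+N$. Landau's inequality applied to
$$(X-1)A=X^{n+1}+(a_{n-1}-1)X^n+\sum_{j=1}^{n-1}(a_{j-1}-a_j)X^j-a_0$$
gives $M(A)\le2b+3N\sqrt n$. This suffices if $b\le6N\sqrt n$.

Otherwise $M(A)\le5b/2$. On the circle $|X|=b/2$, the terms other than $(a_{n-1}-1)X^n$ have total modulus at most $(b/2+N+4)|X|^n<b|X|^n$. By Rouch\'e's theorem, $A$ has a root of modulus greater than $b/2$. One factor then has Mahler measure greater than $b/2$, so the other has Mahler measure at most $5$.
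\end{proof}

\begin{lemma}\label{multiples}
If $D$ is monic of degree $k$, then $\Pro(D\mid A)\le\rho^n(1+37N/M(D))^h$.
\end{lemma}
\begin{proof}
Fix one multiple of $D$ in the box, if there is any. Every multiple in the box differs from it by some $DV$, where $V\in\Z[X]$, $\deg V<h$ and $\|DV\|\le N\sqrt n$. By \eqref{reflect}, we have $\|QV\|\le N\sqrt n/M(D)$. Since $Q(0)=1$, Lemma \ref{triangular} applies to the first $h$ coefficients of $QV$. We conclude using $26\sqrt{n/h}\le37$.
\end{proof}

\begin{prop}\label{large}
There are constants $\ell_0,T_0,c_0>0$ such that, for $n\ge\ell_0k$ and $T\ge T_0$,
$$\Pro\big(A\text{ has a divisor $D$ of degree $k$ with }M(D)>T\big)\ll N^{-k}\min(T,N)^{-c_0n}.$$
\end{prop}
\begin{proof}
Take $T_0=74L^2$. For $t\ge T_0$ and $u:=\min(t,N)\ge2$, we have
$$\rho+37L/t\le\min\big(1-1/(2L),\,38L/u\big)\le u^{-\kappa}$$
for some $\kappa=\kappa(L)>0$. In particular $\rho\le N^{-\kappa}$. Write $A=DE$. By Lemma \ref{shift}, either $M(E)\le5$ or $M(D)\le15N\sqrt n$.

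A given $E$ divides $A$ with probability at most $\rho^h$, because the $h$ lowest coefficients of a multiple of $E$ are determined by the others. By Proposition \ref{count}, the first case contributes at most
$$e^{O(n/\log n)}(L/N)^kN^{-\kappa(n-2k)}\ll N^{-k}N^{-\kappa n/4},$$
provided that $\ell_0$ is large enough.

In the second case, consider the ranges $t<M(D)\le2t$, where $t=2^iT<15N\sqrt n$ and $i\ge0$. Since $t\le15u\sqrt n$, Proposition \ref{count} gives $\nu_k(2t)\le(Cu\sqrt{n/k})^k$. By Lemma \ref{multiples}, each such $D$ divides $A$ with probability at most $\rho^k(\rho+37L/t)^h\le(L/N)^ku^{-\kappa h}$. One range therefore contributes at most
$$N^{-k}\big(C\sqrt{n/k}\big)^ku^{k-\kappa h}\le N^{-k}u^{-\kappa n/2},$$
again for $\ell_0$ large enough. The terms with $t\le N$ form a geometric series, and there are $O(\log n)$ terms with $t>N$. The result follows with $c_0=\kappa/4$.
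\end{proof}

\subsection{Proof of Proposition \ref{exact}}

Choose $\ell_1\ge\ell_0$ so large that $(\pi n/k)^{k/2}\le2^{c_0n}$ whenever $n\ge\ell_1k$. In that range, Lemma \ref{J} gives $N^{-k}2^{-c_0n}\le J_k$. Propositions \ref{fixed} and \ref{large} then give $p_k\le(\nu_k(T_0)+O(1))J_k$, and we conclude by Proposition \ref{count}.

Now let $2k\le n<\ell_1k$, and put $T=15n^{2/5}$. Suppose that $A=DE$ with $\deg D=k$ and $a_0\ne0$. Both factors have degree at least $k$ and a nonzero constant term. By Propositions \ref{count} and \ref{fixed}, the case where one of them has Mahler measure at most $T$ contributes at most
$$(\nu_k(T)+\nu_h(T))J_k\le\exp(O(k/\log2k))J_k.$$

Otherwise, Lemma \ref{shift} gives $T<M(D)<Nn^{1/10}$. Consider the ranges $t<M(D)\le2t$, where $t=2^iT<Nn^{1/10}$ and $i\ge0$. Put $u=\min(t,N)$, so that $t\le un^{1/10}$. Proposition \ref{count} and Lemma \ref{multiples} give
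$$\nu_k(2t)\le(Ctn^{-2/5})^k\le(Cun^{-3/10})^k,\qquad\Pro(D\mid A)\le(L/N)^n(38N/u)^h.$$
One range thus contributes at most $C^nn^{-3k/10}N^{-k}u^{k-h}$. The sum of $u^{k-h}$ over the ranges is $O(\log n)$ if $h>k$, and $O(\log n\log2N)$ if $h=k$. Since $n<\ell_1k$, Lemma \ref{J} gives $C^nn^{-3k/10}N^{-k}\log n\ll J_k$. This completes the proof. \qed

\section{Proofs of the main results}

We now work in the uniform case, with $L=2$. The variance of the coefficients is $\sigma^2=(N^2-1)/12$.

\subsection{The case of a segment}\label{segment}

\begin{lemma}\label{Iup}
For integers $m\ge2$, we have
$$I_m\le(2\pi\sigma^2m)^{-1/2}+\frac{2^{1-m}}{N(m-1)}\qquad\text{and}\qquad I_m\le\frac{1.69}{N\sqrt m}.$$
\end{lemma}
\begin{proof}
Here $|\widehat\mu(\theta)|=|\sin\pi N\theta|/(N|\sin\pi\theta|)$. For $|\theta|<1/N$, the product formula for the sine gives
$$\log|\widehat\mu(\theta)|=-\sum_{i\ge1}\frac{\zeta(2i)}i(N^{2i}-1)\theta^{2i}\le-2\pi^2\sigma^2\theta^2.$$
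For $1/N\le|\theta|\le1/2$ we have $|\widehat\mu(\theta)|\le1/(2N|\theta|)$. Integrating gives the first bound, whose second term can be dropped when $N=2$.

It follows that $N\sqrt m\,I_m$ is at most $\sqrt{8/\pi}$ if $N=2$, and at most $\sqrt{27/(4\pi)}+\sqrt3/8<1.69$ if $N,m\ge3$. Finally, $I_2=1/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Linear interpolation of the logarithm on $[\ell,\ell+1]$ has error at most $1/(8\ell^2)\le1/32$. Thus $\ell^{k-s}(\ell+1)^s\ge(e^{-1/32}n/k)^k$. As $1.69^2e^{1/32}<2.95$, Lemma \ref{Iup} gives
$$J_k\le\Big(\frac{2.95\,k}{N^2n}\Big)^{k/2}.$$
So \eqref{upper} follows from Theorem \ref{master}. The upper bounds in the two asymptotic formulas follow from the same theorem, using $J_k\le I_\ell^k$, the first bound of Lemma \ref{Iup}, and $I_\ell\le I_2=1/N$.

For the lower bounds, let the segment be $\{-H,\dots,H\}$, and consider the event that $a_0\ne0$ and $X^k-1$ divides $A$. Divisibility means that, in each residue class modulo $k$, the $a_j$ with $j<n$ sum to $0$, except in the class of $n$, where they sum to $-1$. There are $s$ classes of size $\ell+1$ and $k-s$ classes of size $\ell\ge2$.

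Let $q_m$ be the law of a sum of $m$ coefficients; it is symmetric and unimodal. For $m\ge2$, the probability that this sum equals $x$ and that its first term is nonzero is
$$\frac1N\sum_{0<|z-x|\le H}q_{m-1}(z).$$
For $x=-1$ this is at least $\frac1N\sum_{z=0}^{H-1}q_{m-1}(z)\ge q_m(0)/3$. In particular $q_m(1)\ge q_m(0)/3$, which also holds for $m=1$. Applying the last inequality to $q_{m-1}$ shows that for $x=0$ the probability is at least $\frac25q_m(0)$. Only the classes of $0$ and $n$ are special, so
\begin{equation}\label{low}
P_k\ge\tfrac19\,q_\ell(0)^{k-s}q_{\ell+1}(0)^s.
\end{equation}

Now $q_m(0)$ is nonincreasing in $m$ and equals $I_m$ for even $m$. Hence $q_m(0)\ge I_{m+1}$ for all $m$. By \eqref{Ilow} and the inequality of the means,
$$P_k\ge\tfrac19\big(2\pi\sigma^2(n/k+3)\big)^{-k/2}\ge\frac19\Big(\frac{3k}{4N^2n}\Big)^{k/2}.$$
The middle expression gives the required lower bound when $k/n\to0$. When $k/n\to1/2$, we have $\ell=2$ and $s=o(k)$. We then use \eqref{low} with $q_2(0)=1/N$ and $q_3(0)\gg1/N$.
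\end{proof}

\begin{remark}
For a general law with $\widehat\mu\ge0$, we have $q_m(0)=I_m$ for all $m$. A class can be given the sum $-1$ by taking its first term equal to $-1$, and the sum $0$ by taking its first two terms equal to $1$ and $-1$, the remaining terms summing to $0$. The same argument then gives $P_k\ge\mu(1)^3J_k$.
\end{remark}

\subsection{Factors of small degree}

For long segments we need a sharper form of Lemma \ref{multiples}.

\begin{lemma}\label{volume}
If $D$ is monic of degree $d<n$ and $M:=M(D)\le N$, then
$$\Pro(D\mid A)\le(2/N)^dM^{d-n}\exp\big(3n\sqrt{M/N}\big).$$
\end{lemma}
\begin{proof}
Put $h=n-d$. The multiples of $D$ in the box lie in a coset of the lattice with basis $X^{h-1}D,\dots,XD,D$. This coset spans an affine subspace $F\subset\R^n$ of dimension $h$. By \eqref{reflect}, the Gram--Schmidt vectors of this basis have length at least $M$. So the open cubes of side $M$ in $F$, centred at the multiples and with edges along these vectors, are disjoint.

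Let $f(x)=\exp(-\operatorname{dist}(x,[a,a+N-1])^2/(MN))$. On each cube we have $\prod_jf(x_j)\ge e^{-hM/(4N)}$.

We use the Brascamp--Lieb inequality in Ball's form \cite{Ball}. It states that if unit vectors $u_j$ and weights $c_j>0$ satisfy $\sum c_j\,u_j\otimes u_j=\mathrm{Id}$, then $\int\prod g_j(y\cdot u_j)^{c_j}dy\le\prod(\int g_j)^{c_j}$ for all integrable $g_j\ge0$. Take for $\sqrt{c_j}\,u_j$ the projection of the $j$-th coordinate vector on the direction of $F$, omitting those that vanish. Then $c_j\le1$ and $\sum c_j=h$. Using $f\le f^{c_j}$ and $-c_j\log c_j\le1-c_j$, we obtain
$$\int_F\prod_jf(x_j)\le\Big(\int_\R f\Big)^h\prod_jc_j^{-c_j/2}\le e^{d/2}\big(N+\sqrt{\pi MN}\big)^h.$$
The number of multiples is therefore at most $2^d(N/M)^h\exp(3h\sqrt{M/N})$.
\end{proof}

In the two proofs below, $T\ge T_0$ is an absolute constant with $T^{c_0}\ge2$.

\begin{proof}[Proof of Theorem \ref{expansion}]
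The difference between the two probabilities lies in $[0,P_1]$. This settles the case $k=1$, and also the case where $n$ is bounded in terms of $k$. We may thus assume that $n$ is large.

If $A$ is reducible and has no root in $U_k$, then either it is counted by $P_k\ll_k(N\sqrt n)^{-k}$, or it has an irreducible non-cyclotomic divisor $D\ne X$ of some degree $d<k$. By Proposition \ref{large}, the divisors with $M(D)>T$ contribute $O(N^{-d}\min(T,N)^{-c_0n})$. There remain $O_k(1)$ polynomials $D$.

Suppose that $N\ge n^2$. The previous contribution is then $O(N^{-d}2^{-n})$, and $\theta_d\le M(X^d-2)=2$. By Lemma \ref{volume}, each remaining $D$ contributes $O_k(N^{-d}\theta_d^{-n})$.

Suppose that $N<n^2$. It is then enough to bound each contribution by $O_k(e^{-c_kn})$ with $c_k>0$, and only the remaining $D$ need attention. We use a separation argument as in \cite{Kon,BV}. By Kronecker's theorem, $D$ has a root $\alpha$ with $|\alpha|>1$. Let $q=\lceil\log N/\log|\alpha|\rceil$, so that $q\ll_k\log N$. Since $|\alpha|^q\ge N$, distinct values of $(a_0,a_q,a_{2q},\dots)$ give distinct sums $\sum_ia_{qi}\alpha^{qi}$. Conditioning on the other coefficients, we get $\Pro(D\mid A)\le N^{-n/q}\le e^{-c_kn}$.
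\end{proof}

\begin{proof}[Proof of Theorem \ref{lehmer}]
On the event in question, $A$ has an irreducible non-cyclotomic divisor $D\ne X$ of degree $d\le n/2$. Fix a small $\eps>0$.
\begin{itemize}
\item The degrees $d\ge\eps n$ contribute $O((2/N)^{\eps n})=O(2^{-n})$, by \eqref{upper}.
\item The divisors with $d<\eps n$ and $M(D)>T$ contribute $O(n2^{-n})$, by Proposition \ref{large}.
\item There remain $e^{o(n)}$ polynomials $D$, by Proposition \ref{count}. Each contributes at most $\Lambda^{-(1-\eps)n}e^{o(n)}$, by Lemma \ref{volume}.
\end{itemize}
As $\Lambda\le2$ and $\eps$ is arbitrary, the upper bound follows.

For the lower bound, fix a monic irreducible non-cyclotomic $D\ne X$ of degree $d$. Let $b$ be the sum of the absolute values of its coefficients, and put $m=n-d-1$. Consider the polynomials
$$D\cdot(X^{n-d}+XV+1),\qquad V\in\Z[X],\ \deg V<m.$$
They have a nonzero constant term, and they lie in the box whenever $\|DV\|_\infty\le H-2b$. By rounding, the number of such $V$ is at least the volume of $\{V\in\R^m:\|DV\|_\infty\le H-3b\}$.

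By Vaaler's theorem \cite{Va}, central sections of a cube of side $1$ have volume at least $1$. So our volume is at least $(2H-6b)^m/\Delta_m$, where $\Delta_m^2$ is the Gram determinant of $D,XD,\dots,X^{m-1}D$. This is the Toeplitz determinant with symbol $|D|^2$, and Szeg\H o's limit theorem \cite{GS} gives $\Delta_m^{1/m}\to M(D)$.

Since $N\to\infty$ and $\log N=o(n)$, we obtain at least $N^nM(D)^{-n}e^{o(n)}$ polynomials. For at most $\nu_{n-d}(1)=e^{o(n)}$ of them, the cofactor of $D$ is a product of cyclotomic polynomials. The probability is thus at least $M(D)^{-n}e^{o(n)}$, and $M(D)$ can be taken arbitrarily close to $\Lambda$.
\end{proof}

\end{document}
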